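\documentclass{amsart}
\usepackage{amssymb,latexsym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\sHom}{\mathcal{H}om}

\begin{document}

\title[The maximal genus in the Range A]
{A short proof of the maximal genus formula for space curves in the Range A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G(d,m)$ denote the largest genus of a smooth connected curve of degree $d$ in $\PP^3$ lying on no surface of degree less than $m$. Hartshorne and Hirschowitz conjectured that $G(d,m)=1+(m-1)d-\binom{m+2}{3}$ in the Range A, that is, for $\frac{m^2+4m+6}{6}\le d<\frac{m^2+4m+6}{3}$. Ballico and Ellia proved this for $m\ge 13.8\cdot 10^5$. We give a short proof which works for all $m\ge 2$. It goes from $m$ to $m+2$ by attaching one smooth curve lying on a quadric. The required control of quadric sections comes from plane sections, by breaking the quadric into two planes.
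\end{abstract}

\maketitle

\section{Introduction}

Given integers $m\ge 2$ and $d\ge 3$, consider the smooth connected curves $C\subset\PP^3$ of degree $d$ such that $h^0(\Ii_C(m-1))=0$. Halphen's problem \cite{Halp} asks for the largest genus $G(d,m)$ of such a curve. Put
$$\beta_m:=\frac{m^2+4m+6}{6},\qquad G_A(d,m):=1+(m-1)d-\binom{m+2}{3}=(m-1)(d-\beta_m).$$
There are no such curves when $d<\beta_m$. The pairs $(d,m)$ with
\begin{equation}\label{eqA}
\beta_m\le d<2\beta_m
\end{equation}
form the Range A, and for them Clifford's theorem gives $G(d,m)\le G_A(d,m)$ (\cite[Theorem 3.3]{h0}).

Hartshorne and Hirschowitz conjectured that this bound is always attained (\cite[page 364]{hh1}). Fl{\o}ystad \cite{fl} and Ballico, Bolondi, Ellia and Mir\'o-Roig \cite{bbem} settled the upper half $d\ge\frac32\beta_m$ by smoothing stick-figures. Ballico and Ellia \cite{be} then treated the lower half for $m\ge 13.8\cdot 10^5$. They combined a long induction with the maximal rank theorem of Ballico, Ellia and Fontanari \cite{bef}. We obtain both halves at once, with no restriction on $m$.

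\begin{theorem}\label{i1}
The equality $G(d,m)=G_A(d,m)$ holds for all integers $m\ge 2$ and $d$ satisfying \eqref{eqA}.
\end{theorem}

The curves of \cite{be} have further cohomological properties, and so do ours. Write $N_C$ for the normal bundle of $C$ in $\PP^3$.

\begin{theorem}\label{i2}
Let $m\ge 2$ and $d$ be integers satisfying \eqref{eqA}. There is a smooth connected curve $C\subset\PP^3$ of degree $d$ and genus $G_A(d,m)$ with
$$h^0(\Ii_C(m-1))=h^1(\Ii_C(m-1))=h^1(N_C(-1))=0.$$
If $m\ge 6$, we may also require $h^1(\Oo_C(m-2))=0$.
\end{theorem}

These statements contain Theorems 1 and 2 of \cite{be}; the second of those assumes $d<\frac32\beta_m$ and $G_A(d,m)\ge 0.34\cdot 10^{15}$. We do not discuss the genera below $G_A(d,m)$, which are the subject of \cite[Theorem 3]{be}.

The proof uses none of the existence results of \cite{bbem,be2,be,bef,fl}. Besides textbook material, it needs only the three standard facts stated at the beginning of Section \ref{Spr}. Section \ref{Srod} outlines the argument and says which ideas are borrowed.

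\section{A roadmap}\label{Srod}

The framework is Hirschowitz's Horace method \cite{hi}, as in \cite{be2,be,bef}. Given a solution $C$ for the integer $m$, take a smooth quadric $Q$ and a partition $C\cap Q=\Gamma\sqcup Z$. Attach to $C$ a curve $D\subset Q$ of type $(p,q)$ passing through $\Gamma$, and smooth $C\cup D$. The result is a solution for $m+2$, provided that $\Gamma$ and $Z$ have suitable cardinalities and behave like general points of $Q$.

In \cite{be,bef} the set $C\cap Q$ is general because $h^1(N_C(-2))=0$. To keep this vanishing, those papers work with disjoint unions of two arithmetically Cohen--Macaulay curves and a non-special curve. Thus almost all of the genus must be put in at the start, and the remainders are absorbed by grids of lines with embedded points. This is the source of the numerical difficulties in \cite{be}.

Our main observation (Lemma \ref{key}) is that the weaker condition $h^1(N_C(-1))=0$ is enough when $p+q$ is odd. This weaker condition passes from $C$ to $C\cup D$ for a wide choice of $p$, $q$ and $\sharp(\Gamma)$ (Lemma \ref{glue}). So $D$ may have large genus, and there is enough freedom to leave no remainder. One numerical lemma shows that this step reaches every degree of the Range A except the two lowest ones. Those are constructed in Section \ref{SB} from a rational curve and some lines.

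The use of $h^1(N(-1))=0$ as a smoothing criterion is taken from Fl{\o}ystad \cite{fl}. Part (b) of Lemma \ref{glue} is the analogue for quadrics of a lemma of Larson on hyperplanes (\cite[\S 2]{l}). In Lemma \ref{key} we cut a set of monomials along a line, as in Dumnicki's method for fat points \cite{du}. Section \ref{SB} is in the style of \cite{hi,be2}. The curves of the two lowest degrees have $d\ge g+3$ when $m\ge3$, so their postulation is known by \cite{be2}; we include a direct construction to avoid relying on that theorem.

\section{Preliminaries}\label{Spr}

The ground field is algebraically closed of characteristic zero. A \emph{curve} $X\subset\PP^3$ is reduced and has at most nodes. It may be disconnected, and $p_a(X):=1-\chi(\Oo_X)$. We use the following facts.

\begin{enumerate}
\item[(F1)] If $h^1(N_X)=0$, the Hilbert scheme is smooth at $X$. We call a general member of the component through $X$ a \emph{general deformation} of $X$. It is smooth if $H^0(N_X)\to T^1_{X,o}$ is onto for each node $o$ of $X$ (\cite[Proposition 1.1]{hh}).
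\item[(F2)] Let $C$ be a smooth curve, transversal to a smooth surface $S$ of degree $j$. If $h^1(N_C(-j))=0$, a general deformation of $C$ meets $S$ in a general set of $j\deg(C)$ points (\cite[Theorem 1.5]{pe}). Indeed, the differential $H^0(N_C)\to H^0(N_C|_{C\cap S})$ of the map $C\mapsto C\cap S$ is onto.
\item[(F3)] A general smooth rational curve $R\subset\PP^3$ of degree $n\ne 2$ has $N_R\cong\Oo_{\PP^1}(2n-1)^{\oplus 2}$, and so $h^1(N_R(-2))=0$ (\cite[Proposition 6]{ev}; the case $n=1$ is obvious).
\end{enumerate}

We define $\beta_m$ and $G_A(d,m)$ by the same formulas for $m=1$. Direct computation gives
\begin{gather}
G_A(d+\sigma,m+2)-G_A(d,m)=2d+(m+1)\sigma-(m+2)^2,\label{eqG}\\
\binom{m+1}{2}+3-2\beta_m=\frac{(m-2)(m-3)}{6}\ge 0.\label{eqtop}
\end{gather}
For $m\ge1$, call a curve $X$ \emph{$m$-good} if $h^0(\Ii_X(m-1))=h^1(N_X(-1))=0$.

\begin{lemma}\label{smooth}
{\rm (a)} A general deformation of an $m$-good curve is smooth and $m$-good.

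{\rm (b)} Let $X=Y\cup L$ be a curve, where $L$ is a line meeting $Y$ in at most one point. If $h^1(N_Y(-1))=0$, then $h^1(N_X(-1))=0$.
\end{lemma}

\begin{proof}
(a) If $X$ is $m$-good, then $N_X$ is $0$-regular in the sense of Castelnuovo--Mumford. Hence $N_X$ is globally generated and $h^1(N_X)=0$. Since $T^1_X$ is a quotient of $N_X$, we may apply (F1) and semicontinuity.

(b) The inclusions $N_Y\subset N_X|_Y$ and $N_L=\Oo_L(1)^{\oplus2}\subset N_X|_L$ have cokernels of finite length. So the outer terms of
$$0\to N_X(-1)|_L(-Y\cap L)\to N_X(-1)\to N_X(-1)|_Y\to 0$$
have no $H^1$.
\end{proof}

In (a), each connected component deforms to a connected curve with the same degree and arithmetic genus.

\begin{lemma}\label{glue}
Let $Q$ be a smooth quadric, $C$ a smooth (possibly empty) curve of degree $d$ transversal to $Q$, and $D\subset Q$ a smooth curve of type $(p,q)$. Put $X:=C\cup D$, $\Gamma:=C\cap D$ and $Z:=(C\cap Q)\setminus\Gamma$.
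\begin{enumerate}
\item[(a)] If $h^0(\Ii_C(m-1))=0$ and $h^0(\Ii_{Z,Q}(m+1-p,m+1-q))=0$, then $h^0(\Ii_X(m+1))=0$.
\item[(b)] If $h^1(N_C(-1))=0$, $h^1(\Ii_{\Gamma,Q}(p-1,q-1))=0$ and $h^0(\Ii_{\Gamma,Q}(p-3,q-3))=0$, then $h^1(N_X(-1))=0$.
\item[(c)] Assume $p_a(C)=G_A(d,m)$. Then $p_a(X)=G_A(d+p+q,m+2)$ if and only if $\sharp(Z)=(m+2-p)(m+2-q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A form of degree $m+1$ vanishing on $X$ vanishes on $D\cup Z$, hence on $Q$. Its quotient by the equation of $Q$ has degree $m-1$ and vanishes on $C$, so it is zero.

(b) We claim that there are exact sequences
\begin{gather*}
0\to\Kk\to N_X\to\Oo_D(2,2)(\Gamma)\to0,\\
0\to\Oo_D(p,q)(-\Gamma)\to\Kk\to N_C\to0.
\end{gather*}
The inclusion $\Ii_C(-2)\cong\Ii_Q\Ii_C\subset\Ii_X$ gives a map
$$N_X=\sHom(\Ii_X,\Oo_X)\to\sHom(\Ii_C(-2),\Oo_D)=\Oo_D(2,2)(\Gamma).$$
We let $\Kk$ be its kernel, and map $\Kk$ to $N_X|_C$ by restriction. Away from $\Gamma$ the claim is just the normal bundle sequence of $D\subset Q\subset\PP^3$.

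At a point of $\Gamma$ choose local coordinates with $\Ii_Q=(z)$, $\Ii_D=(y,z)$ and $\Ii_C=(x,y)$. Then $\Ii_X=(y,xz)$, and a section $\phi$ of $N_X$ is an arbitrary pair $(\phi(y),\phi(xz))$ of functions on $X$. The map above sends $\phi$ to $\phi(xz)|_D$. So it is onto, and $\Kk$ consists of the pairs whose second entry is divisible by $z$. The same condition defines $N_C$ inside $N_X|_C$, so $\Kk$ maps onto $N_C$. The kernel of $\Kk\to N_C$ is given by $\phi(xz)=0$ and $\phi(y)\in x\Oo_X$. It is therefore
$$\sHom(\Ii_X/\Ii_Q\Ii_C,\ \Ii_C/\Ii_X)=\sHom(\Ii_{D\cup Z,Q},\Oo_D(-\Gamma))=\Oo_D(p,q)(-\Gamma),$$
which proves the claim.

Now twist both sequences by $\Oo(-1)$. For each integer $j$ we have
$$0\to\Oo_Q(-j,-j)\to\Ii_{\Gamma,Q}(p-j,q-j)\to\Oo_D(p-j,q-j)(-\Gamma)\to0.$$
The case $j=1$ gives $h^1(\Oo_D(p-1,q-1)(-\Gamma))=0$. The case $j=3$ gives $h^0(\Oo_D(p-3,q-3)(-\Gamma))=0$. Since $\omega_D=\Oo_D(p-2,q-2)$, the latter means that $h^1(\Oo_D(1,1)(\Gamma))=0$. Together with $h^1(N_C(-1))=0$, these vanishings give $h^1(N_X(-1))=0$.

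(c) We have $\sharp(\Gamma)=2d-\sharp(Z)$ and
\begin{equation}\label{eqpa}
p_a(X)=p_a(C)+(p-1)(q-1)+\sharp(\Gamma)-1.
\end{equation}
By \eqref{eqG}, we get $G_A(d+p+q,m+2)-p_a(X)=\sharp(Z)-(m+2-p)(m+2-q)$.
\end{proof}

\section{From plane sections to quadric sections}\label{SQ}

A finite subset $W$ of a smooth quadric $Q$ has \emph{maximal rank in bidegree $(a,b)$} if $H^0(\Oo_Q(a,b))\to H^0(\Oo_W(a,b))$ is injective or surjective.

\begin{lemma}\label{key}
Let $C$ be a smooth curve of degree $d$ with $h^1(N_C(-1))=0$. Fix integers $r$ and $M$ with $0\le r\le 2d$. After replacing $C$ by a general deformation, we can find a smooth quadric $Q$ transversal to $C$ and a partition $C\cap Q=\Gamma\sqcup Z$ with $\sharp(\Gamma)=r$, such that $\Gamma$ and $Z$ both have maximal rank in every bidegree $(a,b)$ with $a+b$ odd and $a,b\le M$.
\end{lemma}

\begin{proof}
Choose coordinates $x_0,\dots,x_3$ such that the planes $x_0=0$ and $x_1=0$ are transversal to $C$. Let $S_0$ and $S_1$ be the corresponding sections of $C$. By (F2), applied once to each plane, we may assume that each $S_i$ is general in its own plane. Nothing is assumed about the pair $(S_0,S_1)$. Write the points of $S_1$ as $(1:0:\xi:\eta)$ and those of $S_0$ as $(0:\xi\eta:\xi:\eta)$, with $\xi\eta\ne0$. Since distinct monomials are linearly independent, generality gives the following property.
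\begin{enumerate}
\item[$(*)$] Evaluating any set of monomials $\xi^i\eta^j$, $0\le i,j\le M$, on any subset of $S_0$, or on any subset of $S_1$, gives a matrix of maximal rank.
\end{enumerate}

Let $Q_t$ be the quadric $x_0x_1=tx_2x_3$. For $t\ne0$ it is smooth and has the chart $(u,v)\mapsto(1:tuv:u:v)$. In this chart $H^0(\Oo_{Q_t}(a,b))$ has the basis $u^iv^j$, $0\le i\le a$, $0\le j\le b$. The curve $C$ meets $Q_0$ transversally. So, over an \'etale neighborhood of $t=0$, the scheme $C\cap Q_t$ consists of $2d$ distinct moving points, one issuing from each point of $S_0\cup S_1$. As $t\to0$ we have
\begin{align*}
(u,v)=(x_2/x_0,\,x_3/x_0)&\to(\xi,\eta)&&\text{for a point issuing from }S_1,\\
(tu,tv)=(x_1/x_3,\,x_1/x_2)&\to(\xi,\eta)&&\text{for a point issuing from }S_0.
\end{align*}
Let $\Gamma$ consist of $\lfloor r/2\rfloor$ points issuing from $S_0$ and $\lceil r/2\rceil$ points issuing from $S_1$, and let $Z$ be its complement. Let $W$ be either $\Gamma$ or $Z$. If $w_i$ of its points issue from $S_i$, then $|w_0-w_1|\le1$.

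We may assume $a,b\ge0$. Write $a+b=2c-1$. Call $u^iv^j$ \emph{low} if $i+j<c$ and \emph{high} otherwise. The involution $(i,j)\mapsto(a-i,b-j)$ exchanges the two classes, so each has $n:=(a+1)(b+1)/2$ elements.

Consider the evaluation matrix, with rows indexed by $W$ and columns by the monomials. Multiply the rows coming from $S_0$ by $t^c$, and the column of each high monomial $u^iv^j$ by $t^{i+j-c}$. The entries become
$$
\begin{array}{c|cc}
&\text{low}&\text{high}\\ \hline
S_1&u^iv^j&t^{i+j-c}\,u^iv^j\\
S_0&t^{c-i-j}(tu)^i(tv)^j&(tu)^i(tv)^j
\end{array}
$$
All of them are regular at $t=0$. There the lower left block vanishes, and the two diagonal blocks have maximal rank by $(*)$. Hence for general $t$ the rank is at least
$$\min\{w_1,n\}+\min\{w_0,n\}=\min\{w_0+w_1,2n\},$$
where the equality holds because $|w_0-w_1|\le1$. Only finitely many bidegrees are involved, so we may take $Q:=Q_t$ with $t$ general.
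\end{proof}

\begin{remark}
The parity assumption cannot be dropped. A conic has $h^1(N_C(-1))=0$, but its four points on $Q$ are coplanar, so they do not have maximal rank in bidegree $(1,1)$.
\end{remark}

\section{Assertion $A(d,m)$}\label{SA}

For $m\ge1$ and $d\ge\beta_m$ we consider the following statement.

\medskip
\quad{\bf Assertion} $A(d,m)$: There is a smooth connected $m$-good curve of degree $d$ and genus $G_A(d,m)$.
\medskip

We say that a pair of integers $(p,q)$ is \emph{admissible for $(d,m)$} if $1\le p<q\le m+2$, the sum $p+q$ is odd, and the integer $r:=2d-(m+2-p)(m+2-q)$ satisfies
\begin{equation}\label{eqr}
\max\{1,(p-2)(q-2)\}\le r\le pq.
\end{equation}

\begin{lemma}\label{step}
If $(p,q)$ is admissible for $(d,m)$, then $A(d,m)$ implies $A(d+p+q,m+2)$.
\end{lemma}

\begin{proof}
Take $C$ as in $A(d,m)$ and apply Lemma \ref{key} with this $r$ and with $M=m+1$. We have $\sharp(Z)=h^0(\Oo_Q(m+1-p,m+1-q))$. Since $p+q$ is odd, Lemma \ref{key} and \eqref{eqr} give
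\begin{gather*}
h^0(\Ii_{Z,Q}(m+1-p,m+1-q))=0,\\
h^1(\Ii_{\Gamma,Q}(p-1,q-1))=h^0(\Ii_{\Gamma,Q}(p-3,q-3))=0.
\end{gather*}
Moreover $h^2(\Ii_{\Gamma,Q}(p-2,q-2))=h^2(\Oo_Q(p-2,q-2))=0$. So $\Ii_{\Gamma,Q}(p,q)$ is $0$-regular, hence globally generated. A general $D\in|\Ii_{\Gamma,Q}(p,q)|$ therefore misses $Z$ and is smooth at the points of $\Gamma$. It is smooth elsewhere by Bertini's theorem, and it is connected because $p,q\ge1$.

Since $r\ge1$, the curve $C\cup D$ is connected. By Lemma \ref{glue} it is $(m+2)$-good and has arithmetic genus $G_A(d+p+q,m+2)$. Smooth it by Lemma \ref{smooth}(a).
\end{proof}

\section{A numerical lemma}\label{SN}

\begin{lemma}\label{num}
Let $m\ge1$ and $d'$ be integers with $\beta_{m+2}+2\le d'<2\beta_{m+2}$. Then $d'=d+p+q$, where $\beta_m\le d<2\beta_m$ and $(p,q)$ is admissible for $(d,m)$.
\end{lemma}

\begin{proof}
If $m=1$, then $d'\in\{7,8\}$ and $(p,q)=(2,3)$ works. Assume $m\ge2$ and put $s:=m+2$, so that $\beta_m=(s^2+2)/6\ge3$. Let $\sigma$ be the largest odd integer such that $d:=d'-\sigma$ and $\tau:=\sigma-s$ satisfy
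\begin{equation}\label{eqs}
d\ge\beta_m\qquad\text{and}\qquad 2d>m(\tau-2).
\end{equation}
Put $e:=2d+s\tau$. If $p+q=\sigma$, the integer $r$ in \eqref{eqr} equals $e-pq$.

\smallskip
\quad\emph{Claim:} We have $d<2\beta_m$, \ $3\le\sigma\le2s-1$ \ and \ $\sigma\le e\le\sigma^2/2$.

\smallskip
\quad\emph{Proof of the Claim:} Suppose $\sigma\ge2s+1$. Then \eqref{eqs} gives $d>\binom{m+1}{2}$, so
$$d'\ge\binom{m+1}{2}+2s+2=\binom{s+1}{2}+3\ge2\beta_s$$
by \eqref{eqtop}, a contradiction. Thus $\sigma\le2s-1$. Note that $e\le\sigma^2/2$ is equivalent to $4d\le s^2+\tau^2$. Since \eqref{eqs} fails for $\sigma+2$, one of the following two cases occurs.

\quad (a) Assume $d<\beta_m+2$. Then $d<2\beta_m$, and $\sigma>\beta_s-\beta_m=2(m+3)/3>3$. By \eqref{eqG},
$$e-\sigma=G_A(d',s)-G_A(d,m)\ge2(m+1)-2(m-1)>0.$$
If $s\ge6$, then $d<(s^2+14)/6\le s^2/4$. If $s=4$ or $s=5$, then $d\le4$ or $d\le6$ respectively. In all cases $4d\le s^2$.

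\quad (b) Assume $2d\le m\tau+4$. Since $d\ge3$, we have $\tau\ge1$. Hence $\sigma>3$ and $e\ge s+\tau=\sigma$. Also
$$4d\le2m\tau+8\le m^2+\tau^2+8\le s^2+\tau^2.$$
Finally, substituting $\tau=d'-d-s$ in $2d\le m\tau+4$ gives
$$sd\le m(d'-s)+4<m(2\beta_s-s)+4=s(s^2-s+4)/3,$$
and so $d<(s^2+2)/3=2\beta_m$. The Claim is proved.

\smallskip
Put $p_0:=\max\{1,\tau\}$. The conditions $1\le p<q\le s$, with $q=\sigma-p$, say that $p_0\le p\le(\sigma-1)/2$. By the Claim this interval is not empty, and at its right end $2pq=(\sigma^2-1)/2\ge e$. Take the least $p$ in the interval with $2pq\ge e$. Then $r\le pq$, and it remains to check the lower bound in \eqref{eqr}.

If $p>p_0$, then $p\ge2$ and $e>2(p-1)(q+1)$, so $r>(p-2)(q+2)+2$. If $p=p_0=1$, then $r=e-\sigma+1\ge1$, while $(p-2)(q-2)\le0$. If $p=p_0\ge2$, then $(p,q)=(\tau,s)$, and $r=2d>(p-2)(q-2)\ge0$ by \eqref{eqs}. In each case \eqref{eqr} holds.
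\end{proof}

\section{Assertion $B(m)$ and the two lowest degrees}\label{SB}

For $m\ge1$ write $\beta_m=d_m+\theta_m$ with $d_m:=\lfloor\beta_m\rfloor$. Then
\begin{equation}\label{eqth}
\theta_m=0,\ \tfrac56,\ 0,\ \tfrac12,\ \tfrac13,\ \tfrac12\qquad\text{for}\qquad m\equiv0,\ 1,\ 2,\ 3,\ 4,\ 5\pmod 6.
\end{equation}
Put $\lambda_m:=(m-1)\theta_m=-G_A(d_m,m)$, a non-negative integer.

\medskip
\quad{\bf Assertion} $B(m)$: There is an $m$-good curve of degree $d_m$ which is the disjoint union of a smooth rational curve and $\lambda_m$ lines.
\medskip

Such a curve has arithmetic genus $-\lambda_m=G_A(d_m,m)$.

\begin{lemma}\label{low}
Assume $B(m)$. Then $B(m+2)$ holds, and so does $A(d',m+2)$ for the two integers $d'$ with $\beta_{m+2}\le d'<\beta_{m+2}+2$.
\end{lemma}

\begin{proof}
Put $\lambda:=\lambda_m$, $\lambda':=\lambda_{m+2}$, $\mu:=\lambda-\lambda'$ and $\delta:=d_{m+2}-d_m$. By \eqref{eqth}, the number $\epsilon:=\theta_m-\theta_{m+2}$ satisfies $|\epsilon|\le\frac13$. Since $\delta=\frac23(m+3)+\epsilon$ and $\mu=(m-1)\epsilon-2\theta_{m+2}$, we get $2m+5\le3\delta\le2m+7$ and $3|\mu|\le m+4$. It follows that
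\begin{equation}\label{eqb1}
3\le\delta\le m+2\le2\delta,\qquad|\mu|<\delta,\qquad m+2+\mu\le2\delta.
\end{equation}
If $\lambda'>0$, then $\frac13\le\theta_{m+2}<1$, and so
\begin{equation}\label{eqb2}
m+2-\delta\le\lambda'\le m.
\end{equation}

Let $C$ be given by $B(m)$, and let $R$ be its distinguished rational component. The degree of $R$ is $n=\beta_m-m\theta_m\ge(m^2-m+6)/6$, and $n=1,3,3$ for $m=1,2,3$. Thus $n\ne2$, and $2n\ge m+2$ if $m\ge2$. Being $m$-good is an open condition. So by (F3) and (F2) we may assume that $C$ meets a smooth quadric $Q$ in $2d_m$ general points.

We attach a smooth curve $D\subset Q$ of type $(p,q)$ which contains $k$ points of $R$, one point on each of $l$ of the $\lambda$ lines, and no other point of $C$. The table lists our choices. Its last two columns give the degree of $X:=C\cup D$ and its arithmetic genus, computed by \eqref{eqpa}.
$$
\begin{array}{c|c|c|c|c|c|c}
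&\text{if}&(p,q)&k&l&\deg(X)&p_a(X)\\ \hline
\text{(i)}&\mu<0&(0,\delta)&\delta+\mu&0&d_{m+2}&-\lambda'\\
\text{(ii)}&\mu\ge0&(1,\delta-1)&1&\mu&d_{m+2}&-\lambda'\\
\text{(iii)}&\lambda'=0&(2,\delta-1)&m+4-\delta&\lambda&d_{m+2}+1&m+1\\
\text{(iv)}&\lambda'>0&(1,\delta)&m+2-\lambda'&\lambda&d_{m+2}+1&m+1-\lambda'\\
\text{(v)}&\lambda'>0&(2,\delta)&2m+4-\delta-\lambda'&\lambda&d_{m+2}+2&2m+2-\lambda'
\end{array}
$$

\quad (a) We check that $D$ exists. From \eqref{eqb1}, \eqref{eqb2} and $3\delta\ge m+6$ we obtain the following bounds.
\begin{enumerate}
\item[(i)] $1\le k<\delta$.
\item[(ii)] $k=1\le\delta-1$ and $l<\delta$.
\item[(iii)] $2\le k\le\min\{m+1,2\delta-2\}$ and $l=\mu<\delta$.
\item[(iv)] $2\le k\le\delta$ and $k+l=m+2+\mu\le2\delta$.
\item[(v)] $2\le k\le m+2\le2\delta$ and $k+l=(m+2+\mu)+(m+2-\delta)\le3\delta$.
\end{enumerate}
In all cases $1\le k\le m+2$, so $k\le2n=\sharp(R\cap Q)$ if $m\ge2$. For $m=1$ only (i), (iv) and (v) occur, each with $k=2=2n$.

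In case (i) we take for $D$ a union of $\delta$ lines of one ruling, $k$ of them through points of $R\cap Q$ and the others general. In the other cases we have $k\le pq$ and $k+l\le pq+p+q=\dim|\Oo_Q(p,q)|$. Since $C\cap Q$ is general, there is a smooth connected curve of type $(p,q)$ through the $k+l$ chosen points which misses the remaining ones.

\quad (b) We check that $X$ is $(m+2)$-good. In every row of the table $p_a(X)=G_A(\deg(X),m+2)$ and $p,q\le m+2$. By Lemma \ref{glue}(c), the set $(C\cap Q)\setminus D$ consists of $h^0(\Oo_Q(m+1-p,m+1-q))$ points. They are general, so Lemma \ref{glue}(a) gives $h^0(\Ii_X(m+1))=0$.

In cases (ii)--(v) we have $p\le2$, and $R\cap D$ consists of $k\le pq$ general points of $Q$. Hence Lemma \ref{glue}(b) gives $h^1(N_{R\cup D}(-1))=0$. Now $X$ is obtained from $R\cup D$, or from $R$ in case (i), by adding pairwise disjoint lines, each meeting that curve at most once. Thus $h^1(N_X(-1))=0$ by Lemma \ref{smooth}(b).

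\quad (c) Smooth $X$ by Lemma \ref{smooth}(a). In cases (i) and (ii), $X$ is the disjoint union of a connected curve of arithmetic genus $0$ and $\lambda'$ lines, so we get $B(m+2)$. In the other cases $X$ is connected. If $\lambda'=0$, the two degrees $d'$ are $d_{m+2}$ and $d_{m+2}+1$, and they are covered by $B(m+2)$ and (iii). If $\lambda'>0$, they are $d_{m+2}+1$ and $d_{m+2}+2$, and they are covered by (iv) and (v).
\end{proof}

\section{Proofs of Theorems \ref{i1} and \ref{i2}}\label{Se}

\begin{proof}[Proof of Theorem \ref{i1}]
We first recall the upper bound from \cite{h0}. Let $C$ be a smooth connected curve of degree $d<2\beta_m$ and genus $g$ with $h^0(\Ii_C(m-1))=0$. Then
$$h^0(\Oo_C(m-1))\ge\binom{m+2}{3}=1+(m-1)\beta_m>1+\frac{(m-1)d}{2}.$$
By Clifford's theorem $\Oo_C(m-1)$ is non-special, and Riemann--Roch gives $g\le G_A(d,m)$.

For the lower bound we prove by induction on $m\ge1$ that $B(m)$ holds and that $A(d,m)$ holds for all $d$ satisfying \eqref{eqA}. A smooth curve of type $(p,q)$ with $p\le2$ on a smooth quadric has $h^1(N(-1))=0$, by Lemma \ref{glue}(b) with $C=\emptyset$. So for $m=1$, a line gives $B(1)$, and the types $(1,1)$ and $(1,2)$ give $A(2,1)$ and $A(3,1)$. For $m=2$, the types $(1,2)$, $(2,2)$ and $(2,3)$ give $A(3,2)$, $A(4,2)$ and $A(5,2)$, and the first of them also gives $B(2)$.

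Assume the statement for $m$. Lemma \ref{low} gives $B(m+2)$, and $A(d',m+2)$ for $\beta_{m+2}\le d'<\beta_{m+2}+2$. Lemmas \ref{num} and \ref{step} give $A(d',m+2)$ for $\beta_{m+2}+2\le d'<2\beta_{m+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{i2}]
Take $C$ as in $A(d,m)$. We have just seen that $\Oo_C(m-1)$ is non-special, so $h^0(\Oo_C(m-1))=\binom{m+2}{3}$. Hence $h^1(\Ii_C(m-1))=h^0(\Ii_C(m-1))=0$.

Now assume $m\ge6$. Then \eqref{eqtop} gives $d\le\binom{m+1}{2}$. By (F2) we may assume that $C$ meets a plane $H$ in $d$ general points, so $h^1(\Ii_{C\cap H,H}(j))=0$ for all $j\ge m-1$. For these $j$ the map $H^2(\Ii_C(j-1))\to H^2(\Ii_C(j))$ is therefore injective. Its target vanishes for $j\gg0$, so $h^1(\Oo_C(m-2))=h^2(\Ii_C(m-2))=0$.
\end{proof}

\end{document}
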